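\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\sdet}{sdet}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\LIM}{LIM}
\DeclareMathOperator*{\fp}{f.p.}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbf E}
\newcommand{\ii}{\mathbf i}
\newcommand{\an}{\mathrm{an}}
\newcommand{\comb}{\mathrm{comb}}
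\newcommand{\RS}{\mathrm{RS}}
\newcommand{\Mil}{\mathrm{M}}

\begin{document}

\title[A square root of the complex valued Ray--Singer torsion]
{A canonical square root of the\\ complex valued Ray--Singer torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We define an analytic torsion for every flat complex vector bundle over a closed
manifold, using the determinant of a first order operator built from a vector
field. No bilinear form is needed. We prove an anomaly formula which holds for all
auxiliary connections, flat or not, and we show that the resulting invariant is
Turaev's torsion itself, with its phase and its sign. Its square is the torsion of
Burghelea and Haller whenever the latter is defined.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S:intro}

Let $E$ be a complex vector bundle of rank $r$ over a closed connected Riemannian
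manifold $(M,g)$, with flat connection $\nabla$ and de Rham differential $d$. Assume
for the moment that $\chi(M)=0$. Given a non-degenerate symmetric bilinear form $b$ on
$E$, Burghelea and Haller \cite{BH07} transpose $d$ with respect to $g$ and $b$, and
from the resulting Laplacians they form
$$
\prod_q{\det}'(\Delta_{b,q})^{(-1)^qq}\in\C^\times.
$$
Their anomaly formula \cite[Theorem~4.2]{BH07} shows that, suitably corrected, this
product is invariant under deformations of $g$ and $b$. They conjectured that the
invariant is the square of Turaev's torsion \cite{T86,T90,FT00}. Su and Zhang
\cite{SZ08} proved this, see also \cite{BH10}. The theory has two limitations. The form
$b$ need not exist; on a line bundle, for instance, it exists only if $2c_1=0$. One
then has to pass to a multiple of $E$, and a root of unity is lost
\cite[Remark~4.6]{BH07}. Moreover, even if $b$ exists, the square forgets the sign of
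the torsion.

In this paper we remove both limitations. We replace $b$ by an \emph{arbitrary}
connection $\nabla'$ on $E$, and put $\delta=-\sum_i\iota_{e_i}\nabla'_{e_i}$ and
$\Delta=d\delta+\delta d$. In general $\delta^2\neq0$. Let $X$ be a unit vector field
and $\hat c(X)=X^\flat\wedge{}+\iota_X$. If $\Delta$ is invertible, our torsion is, up
to local factors,
\begin{equation}\label{E:intro}
\det\bigl(\hat c(X)(d+\delta)|_{\Omega^{\mathrm{even}}(M;E)}\bigr)^{-1}
\cdot\prod_q\det(\Delta_q)^{(-1)^q\lfloor q/2\rfloor}.
\end{equation}
All determinants are zeta regularized and all exponents are integers. Our first
result, Theorem~\ref{T:anom}, is an anomaly formula for \eqref{E:intro} under changes
of $g$, $X$ and $\nabla'$. It contains the anomaly formula of \cite{BH07}. Connections
form an affine space, so no analogue of the homotopy class of $b$ remains. Our second
result, Theorems~\ref{T:red} and \ref{T:abs}, is that \emph{the invariant so obtained
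equals the sign refined torsion of Turaev}. It holds for every flat bundle, acyclic or
not, and in every dimension, whether or not $M$ is orientable. After subtracting a
trivial bundle it holds for every Euler characteristic.

Section~\ref{S:prel} collects background material, and Section~\ref{S:comb} recalls
the combinatorial torsion with its sign. The analytic torsion is defined in
Section~\ref{S:an}. In Section~\ref{S:CM} we state the comparison theorem and draw
consequences. Section~\ref{S:anom} derives the anomaly formula from a local
computation, which is carried out in Section~\ref{S:symb}. The comparison theorem is
proved in Section~\ref{S:witten}. In Section~\ref{S:gen} we discuss the case
$\chi(M)\neq0$ and deduce a Cheeger--M\"uller theorem for an arbitrary non-degenerate
pairing of two flat bundles.

Two other complex valued torsions are close to ours. Cappell and Miller \cite{CM10} use
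the Laplacian with $\nabla'=\nabla$. They need no bilinear form, but what they compute
is the torsion of $E\oplus E^*$. On an oriented manifold Poincar\'e duality turns this
into a square in odd dimensions, and makes the two factors cancel in even dimensions.
Braverman and Kappeler \cite{BK07} obtain an element of the determinant line from a
first order operator, the odd signature operator of an oriented manifold of odd
dimension. It differs from a square root of the quadratic torsion by an exponentiated
rho invariant \cite{BK08}. To our knowledge, no analytic formula for Turaev's torsion
itself, valid for all flat bundles, was known. The recent extension of the
Cheeger--M\"uller theorem to flat superconnections \cite{Mi26} concerns absolute values.

The absolute value of our torsion is computed by the theorem of Bismut and Zhang
\cite{BZ92}, which extends that of Cheeger \cite{C79} and M\"uller \cite{M78} and which
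we use as an input. We do not use \cite{SZ08} or \cite{CM10}. The deformation of
$d+d^*$ by a vector field goes back to Atiyah \cite{A70} and Witten \cite{W82}. The way
we follow the phase of a determinant along a path is inspired by Bismut and Freed
\cite{BF86}; for phases of determinants with a mass term see also \cite{AB05}. The
ideas of using the constant term of an expansion in a large parameter, and of comparing
two locally isomorphic situations, come from Burghelea, Friedlander and Kappeler
\cite{BFK92,BFK96} and from Braverman \cite{Br03}.

\section{Preliminaries}\label{S:prel}

From now on $M$ is a closed connected manifold of dimension $n\geq1$. We fix the
interior $B$ of a smoothly embedded closed $n$-ball and a point $x_0\in B$. Brackets
denote supercommutators. Superscripts $\pm$ denote even and odd parts of graded spaces,
and restrictions of operators to them.

\subsection*{Euler structures}

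A vector field is \emph{admissible} if all its zeros lie in $B$. Homotopies of
admissible fields are always through admissible fields. Such a field $X$ defines an
Euler structure $\mathfrak e_X$: make the zeros non-degenerate and join them to $x_0$
inside $B$. For $n\geq2$ this identifies homotopy classes of admissible fields with
Euler structures based at $x_0$, see \cite{T90} and \cite[Sections~2 and 9]{BH07}.

By a \emph{Morse--Smale gradient} we mean a field $Y=\grad_{g_0}f$ which satisfies
Smale's transversality condition, such that near each zero $x$ there are coordinates
in which $g_0$ is Euclidean and
$f=f(x)-\frac12\sum_{i\leq\ind x}y_i^2+\frac12\sum_{i>\ind x}y_i^2$.

\begin{lemma}\label{L:grad}
Every admissible field $X$ is homotopic to an admissible Morse--Smale gradient.
\end{lemma}

\begin{proof}
This is clear for $n=1$. Let $n\geq2$. Take any Morse--Smale gradient $Y$ and move its
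zeros into $B$ by an isotopy. Since $M\setminus B$ retracts onto a complex of dimension
$n-1$, the only obstruction to a homotopy from $X$ to $Y$ lies in
$H^{n-1}(M\setminus B;\mathcal O_M)=H_1(M,\bar B;\Z)=H_1(M;\Z)$, where $\mathcal O_M$ is
the orientation system. It is represented by the zero set of a generic path of vector
fields from $X$ to $Y$. An isotopy which drags one zero of $Y$ around a loop and fixes
the others changes it by $\pm$ the class of that loop. So the obstruction can be
removed.
\end{proof}

\subsection*{Dirac operators and mass terms}

Let $E$ be a flat complex vector bundle of rank $r$, and let $E_0=M\times E_{x_0}$ be
the trivial one. Parallel transport identifies $E$ with $E_0$ over $B$. Put
$\hat E=E\oplus E_0$, graded by placing $E$ in degree $0$ and $E_0$ in degree $1$.

Let $\EE$ stand for $E$ or $\hat E$, and put $\mathcal E=\Lambda T^*M\otimes\EE$ and
$\Omega=\Gamma(\mathcal E)$, graded by total degree. The de Rham differential $d$ acts
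on each summand in the usual way. Given a metric $g$ and a local orthonormal frame
$e_i$ with dual frame $e^i$, put
$$
c^i=e^i\wedge{}-\iota_{e_i},\qquad\hat c^i=e^i\wedge{}+\iota_{e_i},
$$
and extend linearly to define $c(\xi)$ and $\hat c(X)$. Let
$\mathcal F_k\subseteq\End\mathcal E$ be spanned by the products of at most $k$ of these
$2n$ anticommuting operators with an endomorphism of $\EE$. Endomorphisms of $\EE$ act
with the Koszul sign. Connections on $\EE$ are coupled to the Levi-Civita connection.
We write $\mathcal D$ for the set of operators
\begin{equation}\label{E:class}
D=\sum_ic^i\nabla_{e_i}+Z+K,
\end{equation}
where $Z$ is an odd section of $\mathcal F_1$ and $K$ is an odd smoothing operator.

We treat two cases in parallel.
\begin{itemize}
\item In the \emph{absolute case}, $\EE=E$, the field $X$ has no zeros, and $\phi=0$.
\item In the \emph{reduced case}, $\EE=\hat E$, the field $X$ is admissible, and
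$\phi:M\to[0,1]$ is smooth, compactly supported in $B$, and positive at the zeros of $X$.
\end{itemize}
Over $B$ let $v$ be the odd involution of $\hat E$ which interchanges the summands, so
that $v(\alpha\otimes(e,e'))=(-1)^{\deg\alpha}\alpha\otimes(e',e)$. The \emph{mass term} is
$$
V=\hat c(X)+\phi v.
$$
It is odd, it anticommutes with every $c^i$, and $V^2=|X|^2+\phi^2$ is a positive function.

\subsection*{The Mathai--Quillen form}

The graded algebra associated with $\mathcal F$ is generated over $\End\EE$ by
anticommuting variables $e^i$ and $\hat e^i$, the classes of $c^i$ and $\hat c^i$. The
Berezin integral is given by
$\Ber(\alpha\wedge\hat e^1\cdots\hat e^n)=(-1)^{n(n+1)/2}\pi^{-n/2}\alpha$, and it
vanishes on terms of lower degree in the $\hat e^i$. Its values are forms twisted by the
orientation bundle. The supertrace vanishes on $\mathcal F_{2n-1}$, and
$\str(c^1\hat c^1\cdots c^n\hat c^n)=(-2)^n$ on $\Lambda T^*M$. Therefore
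\begin{equation}\label{E:ber}
(4\pi)^{-n/2}\str(a)\,\mathrm{vol}_g=\Ber\bigl(\str_\EE\bar a\bigr),
\end{equation}
where $\bar a$ is the class of $a$ in $\mathcal F_{2n}/\mathcal F_{2n-1}$. With $R$ the
Riemannian curvature, put
\begin{gather*}
\hat X=\sum_ig(X,e_i)\hat e^i,\qquad
\nabla\hat X=\sum_ie^i\,\widehat{\nabla_{e_i}X},\\
\mathcal R=\tfrac18\sum_{i,j,k,l}g\bigl(e_k,R(e_i,e_j)e_l\bigr)e^ie^j\hat e^k\hat e^l,
\end{gather*}
and define a smooth twisted $(n-1)$-form by
\begin{equation}\label{E:MQ}
\Psi_V=\int_0^\infty\Ber\Bigl(\hat X\exp\bigl(-\mathcal R-\sqrt t\,\nabla\hat X-tV^2\bigr)\Bigr)
\frac{dt}{2\sqrt t}.
\end{equation}
Where $\phi=0$ this is the pullback $X^*\Psi(g)$ of the Mathai--Quillen form, normalized
as in \cite[Definition~3.6]{BZ92}. The Euler form is $\mathrm e(g)=\Ber(e^{-\mathcal R})$.
For a Morse--Smale gradient $Y$ the form $Y^*\Psi(g)$ is integrable, and by
\cite[Section~3]{BZ92} every smooth function $a$ satisfies
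\begin{equation}\label{E:dMQ}
\int_Mda\wedge Y^*\Psi(g)=\sum_{Y(x)=0}(-1)^{\ind x}a(x)-\int_Ma\,\mathrm e(g).
\end{equation}

\subsection*{Regularized traces}

A \emph{weight} is an invertible operator $Q$ which is the sum of a smoothing operator
and an elliptic differential operator of order $m>0$ whose principal symbol has no
eigenvalue in the open left half plane. Cut the plane along a ray in this half plane
which avoids the spectrum, and use the branch with $\log1=0$. For a classical
pseudodifferential operator $L$ put
$$
\log\det Q=-\partial_s|_{s=0}\tr(Q^{-s}),\qquad\tr^Q(L)=\fp_{s=0}\tr(LQ^{-s}),
$$
where $\fp$ denotes the finite part. Neither $\det Q$ nor $\tr^Q$ depends on the ray.
For even $Q$ define $\str^Q$ in the same way, and put $\sdet Q=\det Q^+/\det Q^-$. A
number is called \emph{local} if it is the integral of a density computed from finitely
many homogeneous components of the symbols involved. For the following facts see
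\cite{Se67,KV94,CDMP}.

\begin{proposition}\label{P:facts}\
\begin{enumerate}
\item[(i)] In a smooth family of weights, $\partial_u\log\det Q=\tr^Q(Q^{-1}\dot Q)$.
\item[(ii)] If the weights $Q_1,Q_2$ differ by a smoothing operator, then
$\det Q_2/\det Q_1$ is the Fredholm determinant of $Q_1^{-1}Q_2$.
\item[(iii)] For weights of orders $m_1,m_2$, and with $\res$ the Wodzicki residue,
$$
\tr^{Q_1}(L)-\tr^{Q_2}(L)=-\res\bigl(L(m_1^{-1}\log Q_1-m_2^{-1}\log Q_2)\bigr).
$$
In particular this difference is local.
\item[(iv)] For a bundle endomorphism $Z$ the number $\tr^Q(Z)$ is local.
\end{enumerate}
\end{proposition}

If $F(T)=\sum_{k=0}^N(a_k+b_k\log T)T^k+o(1)$ as $T\to\infty$, we write
$\LIM_{T\to\infty}F(T)=a_0$.

\section{The sign refined Reidemeister torsion}\label{S:comb}

We regard the torsion as a linear form on the determinant line of the cohomology. Its
square is then a bilinear form, as in \cite{BH07}.

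\subsection*{Finite dimensional complexes}

For a finite dimensional graded space $C$ put
$\det C=\Lambda^{\mathrm{top}}C^+\otimes(\Lambda^{\mathrm{top}}C^-)^*$. An isomorphism
$j:C^+\to C^-$ defines a linear form $[j]$ on $\det C$ by $[j](c\otimes(jc)^{-1})=1$.
For an automorphism $a$ of $C^+$ we have $[ja]=\det(a)[j]$. We abbreviate
$$
m_q=(-1)^q\lfloor q/2\rfloor.
$$
The next lemma does not assume $\delta^2=0$. This is the reason why non-flat connections
can be used later.

\begin{lemma}\label{L:fin}
Let $(C,d)$ be a finite dimensional acyclic complex, and let $\delta$ be a map of degree
$-1$ such that $\Delta=[d,\delta]$ is invertible. Then $D=d+\delta$ is invertible, and
$[D^+]\cdot\prod_q\det(\Delta_q)^{-m_q}$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Put $I^q=dC^{q-1}$. Both $d$ and $\delta$ preserve the subspaces $C^{<q}\oplus I^q$. The
successive quotients are $C^{q-1}/I^{q-1}\oplus I^q$, and $d$ maps the first summand
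isomorphically onto the second. On this quotient $D^+$ induces $d$ if $q$ is odd, and
$d^{-1}\Delta|_{I^q}$ if $q$ is even. A similar description holds for $D^-$. So $D$ is
invertible, and $[D^+]\prod_{q\text{ even}}\det(\Delta|_{I^q})^{-1}$ does not depend on
$\delta$. Finally, $\det\Delta_q=\det(\Delta|_{I^q})\det(\Delta|_{I^{q+1}})$, and
$m_q+m_{q-1}$ equals $1$ for even $q$ and $0$ for odd $q$.
\end{proof}

Write an arbitrary finite dimensional complex as $C=H\oplus C'$, with $d|_H=0$ and $C'$
acyclic. Choose a chain contraction $\delta$ of $C'$ and put $\kappa=(d+\delta)^+$. We fix
the sign of the usual isomorphism $\det C=\det H(C)$ by
\begin{equation}\label{E:KM}
(h^+\wedge c)\otimes(h^-\wedge\kappa c)^{-1}\longmapsto h^+\otimes(h^-)^{-1}.
\end{equation}
By Lemma~\ref{L:fin} the contraction does not matter. Nor does the decomposition, because
a chain automorphism which induces the identity in cohomology has superdeterminant one.
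If $\chi(C)=0$, then \eqref{E:KM} identifies $[j\oplus\kappa]$ with $[j]$. Hence, for
complexes of Euler characteristic zero, the operation
$([j_1],[j_2])\mapsto[j_1\oplus j_2]$ commutes with \eqref{E:KM}, without any sign.

\subsection*{Morse complex}

Let $Y$ be an admissible Morse--Smale gradient, and let $C(Y;\EE)$ be the Morse cochain
complex built from the unstable cells of $-Y$. Integration over these cells is a
quasi-isomorphism $\Int:\Omega\to C(Y;\EE)$, see \cite{BZ92}. Thus
$\det C(Y;\EE)=\det H(M;\EE)$.

The involution $v$ acts on $C(Y;\hat E)$. At a zero $x$ it interchanges the two summands
and multiplies by $(-1)^{\ind x}$. Moreover, parallel transport in $B$ gives
$C(Y;E)=C(Y;\Z)\otimes E_{x_0}$ as graded spaces. If $\chi(M)=0$ and $\mathfrak o$ is an
orientation of $\det H(M;\R)$, choose an isomorphism of groups
$k:C^+(Y;\Z)\to C^-(Y;\Z)$ such that $[k]$ is positive on $\mathfrak o$. This determines $[k]$.

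\begin{definition}[Combinatorial torsion]
The \emph{reduced combinatorial torsion} is the linear form
$\rho^\comb_{\hat E,Y}=[v^+]$ on $\det H(M;\hat E)$. If $\chi(M)=0$, the
\emph{combinatorial torsion} is the linear form
$\rho^\comb_{E,Y,\mathfrak o}=[k\otimes1]$ on $\det H(M;E)$.
\end{definition}

The latter is the sign refined torsion of \cite{T86,T90,FT00} for the Euler structure
$\mathfrak e_Y$, written in the convention \eqref{E:KM}. Its square is the form
$\tau^\comb_{E,\mathfrak e_Y}$ of \cite{BH07}. The block matrix
$\bigl(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\bigr)$ has determinant one, so for
$\chi(M)=0$ we have
\begin{equation}\label{E:combsplit}
[v^+]=\bigl[(k\otimes1)\oplus(k^{-1}\otimes1)\bigr].
\end{equation}

\section{The analytic torsion}\label{S:an}

In this section we are in the absolute or in the reduced case, with a metric $g$ and a
mass term $V$.

\subsection*{Determinants of first order operators}

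For $D\in\mathcal D$ and $T\geq0$ put
$$
A=V^{-1}D,\qquad D_T=D+TV=V(A+T).
$$
The operator $A$ is even. Its principal symbol has square $-|\xi|^2/V^2$, so the
eigenvalues of the symbol are imaginary. Hence $A+T$ and $D_T^2$ are weights whenever
$D_T$ is invertible. Let $W$ be a bundle endomorphism plus a smoothing operator. Since $T$
does not enter the principal symbols, Proposition~\ref{P:facts}(iii) shows that
\begin{equation}\label{E:poly}
\bigl(\tr^{A+T}-\tr^{D_T^2}\bigr)(D_T^{-1}W)\quad\text{is a polynomial in $T$.}
\end{equation}
This polynomial does not change when smoothing operators are added to $D$ or $W$. The same
holds for supertraces.

If $D$ is a differential operator, then $A+T$ and $D_T^2$ are elliptic with parameter $T$
in the sense of \cite{Sh01}, the latter with principal symbol $|\xi|^2+T^2V^2$. For large
$T$ their spectra avoid $(-\infty,0]$, and we use this ray to define $\log\det$.

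\begin{lemma}\label{L:LIM}
Let $D\in\mathcal D$ be a differential operator and $Z$ a bundle endomorphism. Then
$$
\LIM_{T\to\infty}\log\det(A^\pm+T)=0,\qquad
\LIM_{T\to\infty}\tr^{A+T}\bigl((A+T)^{-1}Z\bigr)=0.
$$
\end{lemma}

\begin{proof}
Let $N=n+2$. The calculus with parameter gives
$\tr(Z(A+\lambda)^{-N})=\sum_{k=0}^na_k\lambda^{k-N}+O(\lambda^{-N-1})$ as
$\lambda\to\infty$. Insert this into
$$
(A+T)^{-s}=\frac{\Gamma(N)}{\Gamma(s)\Gamma(N-s)}
\int_0^\infty\lambda^{N-s-1}(A+T+\lambda)^{-N}d\lambda.
$$
With new constants $a_k'$ we obtain
$$
\tr\bigl(Z(A+T)^{-s}\bigr)=\sum_{k=0}^n\frac{a_k'\,T^{k-s}}{(s-1)\cdots(s-k)}+O(T^{-1-\Re s}).
$$
The remainder is holomorphic for $-1<\Re s<N$, and its estimate is locally uniform. In the
derivative at $s=0$ only $k=0$ contributes to the power $T^0$. In the finite part at $s=1$
only $k=1$ does. Both contributions are multiples of $\log T$. For the first assertion take
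for $Z$ the projection onto $\mathcal E^\pm$.
\end{proof}

\begin{lemma}\label{L:mu}
Let $D\in\mathcal D$ be a differential operator. Then
$$
\mu(D,V):=\LIM_{T\to\infty}\log\det(D_T^-D_T^+)
$$
exists and is local. If $G$ is invertible and $G-D$ is odd and smoothing, then
$$
\det(G^-G^+)=e^{\mu(D,V)}\det(V^{-1}G^+)\det(V^{-1}G^-).
$$
\end{lemma}

\begin{proof}
The logarithm of the determinant of an operator which is elliptic with parameter has an
expansion with local coefficients \cite[Appendix]{BFK92}. This is the first assertion.

The operators $D_T^\pm$ have index zero, being invertible for large $T$. So near any
$T\geq0$ there is an odd smoothing $K$ such that $G_T=D_T+K$ is invertible. By
Proposition~\ref{P:facts}(ii) the quotient $m(T)=\det(G_T^-G_T^+)/\det(V^{-1}G_T)$ does not
depend on $K$. Since $G_T$ commutes with $G_T^2$, Proposition~\ref{P:facts}(i) gives
$$
\partial_T\log m(T)=\bigl(\tr^{G_T^2}-\tr^{V^{-1}G_T}\bigr)(G_T^{-1}V).
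$$
By \eqref{E:poly}, a continuous logarithm of $m$ on $[0,\infty)$ is a polynomial. By
Lemma~\ref{L:LIM} its constant term is $\mu(D,V)$ modulo $2\pi\ii\Z$. Hence
$m(0)=e^{\mu(D,V)}$.
\end{proof}

\subsection*{Laplacians and the definition}

Let $\nabla'$ be any connection on $\EE$ which preserves the grading. Put
$$
\delta=-\sum_i\iota_{e_i}\nabla'_{e_i},\qquad D=d+\delta,\qquad\Delta=[d,\delta],
\qquad\theta=\str_\EE(\nabla'-\nabla).
$$
Then $D\in\mathcal D$. The Laplacian $\Delta$ preserves degrees, commutes with $d$, and has
principal symbol $|\xi|^2$. Fix $\lambda\geq0$. Let $P$ be the Riesz projection of $\Delta$
for the eigenvalues of modulus at most $\lambda$, a smoothing operator of finite rank. Put
$$
P'=1-P,\qquad C=P\Omega,\qquad\Omega'=P'\Omega,\qquad\Delta'=P+P'\Delta.
$$
The complex $\Omega'$ is acyclic, since $\Delta$ is both invertible and null homotopic on
it. Hence $\det C=\det H(M;\EE)$ and $\chi(C)=0$.

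The operator $\delta$ need not preserve $\Omega'$, so we consider $D'=d+P'\delta P'$ on
$\Omega'$. Here $D'^2=\Delta+(P'\delta P')^2$, and the last term has order zero and degree
$-2$. The Neumann series which expresses the resolvent of $D'^2$ through that of $\Delta$ is
therefore finite. It follows that $D'$ is invertible, and that on $\Omega'$
\begin{equation}\label{E:tri}
(D'^2)^{-s}=\Delta^{-s}+\cdots,\qquad D'^{-1}(D'^2)^{-s}=d\Delta^{-s-1}+\cdots,
\end{equation}
where the dots stand for operators of negative degree.

Choose an isomorphism $j:C^+\to C^-$. Let $D_j$ act by $j$ on $C^+$, by $j^{-1}$ on $C^-$
and by $D'$ on $\Omega'$. It is invertible, and $D_j-D$ is smoothing. Define a linear form on
$\det H(M;\EE)$ by
\begin{equation}\label{E:def}
\rho_{g,\nabla',V}=[j]\cdot\frac{\prod_q\det(\Delta'_q)^{m_q}}{\det(V^{-1}D_j^+)}
\cdot\exp\Bigl(\frac12\int_M\theta\wedge\Psi_V-\frac12\mu(D,V)\Bigr).
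\end{equation}

\begin{lemma}
The form $\rho_{g,\nabla',V}$ does not depend on $j$ or $\lambda$.
\end{lemma}

\begin{proof}
Independence of $j$ follows from Proposition~\ref{P:facts}(ii). Increasing $\lambda$ splits
$\Omega'=C''\oplus\Omega''$, with $C''$ finite dimensional. Let $\gamma$ be the off-diagonal
part of $P'\delta P'$ in this splitting. It is smoothing, and $[d,\gamma]=0$ because $d$ and
$\Delta$ are diagonal. Thus $D'-t\gamma$ is invertible and satisfies \eqref{E:tri} for all
$t$. Consequently
$$
\partial_t\log\det\bigl(V^{-1}(D_j-t\gamma)^+\bigr)=-\tr_{\Omega'^+}(d\Delta^{-1}\gamma)=0,
$$
the last operator being off-diagonal. So we may delete $\gamma$. Let $D''$ be the block of
$D'$ on $C''$, and use $j\oplus D''^+$ for the larger value of $\lambda$. The denominator in
\eqref{E:def} is then unchanged. By Lemma~\ref{L:fin} we have
$[j\oplus D''^+]=[j]\prod_q\det(\Delta_q|_{C''})^{m_q}$, which compensates the change in the
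numerator.
\end{proof}

The following theorem is proved in Section~\ref{S:anom}.

\begin{theorem}[Anomaly formula]\label{T:anom}
The form $\rho_{g,\nabla',V}$ does not depend on $g$, $\nabla'$ or $\phi$. It does not change
when $X$ is deformed through nowhere vanishing fields in the absolute case, or through
admissible fields in the reduced case.
\end{theorem}

\begin{definition}[Analytic torsion]
We call this linear form the \emph{analytic torsion} and denote it by $\rho^\an_{\EE,X}$.
\end{definition}

\subsection*{Basic properties of the analytic torsion}

On $\Omega'$ we have $\Delta^{-s}=[d,P'\delta\Delta^{-s-1}]$, so that
$\prod_q\det(\Delta'_q)^{(-1)^q}=1$. Together with \eqref{E:tri} and Lemma~\ref{L:mu} this gives
\begin{equation}\label{E:prod}
\prod_{q\text{ odd}}\det\Delta_q'=\prod_{q\text{ even}}\det\Delta_q'
=e^{\mu(D,V)}\det(V^{-1}D_j^+)\det(V^{-1}D_j^-).
\end{equation}
Squaring \eqref{E:def} we therefore find
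\begin{equation}\label{E:square}
\rho_{g,\nabla',V}^2=[j]^2\cdot\frac{\prod_q\det(\Delta_q')^{(-1)^qq}}{\sdet(V^{-1}D_j)}
\cdot\exp\int_M\theta\wedge\Psi_V.
\end{equation}

Suppose $V$ and an invertible $G\in\mathcal D$ are selfadjoint for some Hermitian metric $h$
on $\EE$. The adjoint of $V^{-1}G^+$ is then conjugate, by $V$, to $V^{-1}G^-$. Hence
\begin{equation}\label{E:herm}
\det(V^{-1}G^-)=\overline{\det(V^{-1}G^+)}.
\end{equation}
If $V$ and $G$ are in addition real, then $\sdet(V^{-1}G)=1$.

Now let $\nabla'$ be the $h$-adjoint of $\nabla$. Then $\delta=d^*$, and $\theta$ and $\mu$ are
real. Thus
\begin{equation}\label{E:phase}
\rho_{g,\nabla',V}\text{ is a positive multiple of }[j]/\det(V^{-1}D_j^+).
\end{equation}
Taking $j$ unitary in \eqref{E:square} and using \eqref{E:herm}, we get
\begin{equation}\label{E:mod}
|\rho_{g,\nabla',V}(\cdot)|^2=\|\cdot\|_\RS^2\cdot\exp\int_M\theta\wedge\Psi_V,
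\end{equation}
where $\|\cdot\|_\RS$ is the Ray--Singer metric of $g$ and $h$.

Next let $F$ be a second flat bundle, and let $b:E\otimes F\to\C$ be a smooth non-degenerate
pairing. Define auxiliary connections on $E$ and $F$ by
$$
d\,b(e,e')=b(\nabla'e,e')+b(e,\nabla e')=b(\nabla e,e')+b(e,\nabla'e').
$$
Both are flat, and both give the same form $\theta=\theta_b:=\tr(b^{-1}\nabla b)$. With respect
to the pairing of $\Omega(M;E)$ and $\Omega(M;F)$ defined by $g$ and $b$, the operator $\delta_E$
is the transpose of $d_F$, and $\delta_F$ is the transpose of $d_E$. So the Laplacians are
transposes of each other, and $C_E$ is paired non-degenerately with $C_F$. Let $\tau(\lambda)$ be
the pairing of $\det H(M;E)$ with $\det H(M;F)$ induced via \eqref{E:KM}, and put
$$
\tau^\RS_{E,F,g,b}=\tau(\lambda)\cdot\prod_q\det(\Delta'_{E,q})^{(-1)^qq}.
$$
This needs no mass term and makes sense for every $\chi(M)$. It does not depend on $\lambda$.
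Indeed, on an acyclic spectral subcomplex the induced pairing is
$[D_E^+]\otimes[(D_F^-)^{-1}]=[D_E^+]\otimes[D_F^+]/\det\Delta^+$, and by Lemma~\ref{L:fin} this
equals $\prod_q\det(\Delta_q)^{(-1)^qq}$.

\begin{proposition}\label{P:pair}
In the absolute case,
$$
\rho^\an_{E,X}\otimes\rho^\an_{F,X}=\tau^\RS_{E,F,g,b}\cdot\exp\int_M\theta_b\wedge\Psi_V.
$$
If $b$ is parallel over $B$, the same holds in the reduced case for $\hat E$, $\hat F$ and the
pairing $b\oplus b_{x_0}$.
\end{proposition}

\begin{proof}
In both cases the two mass terms are transposes of each other, and so are $D_E$ and $D_F$.
Hence the two numbers $\mu$ agree. Choose $j_F=(j_E^t)^{-1}$. Then
$[j_E]\otimes[j_F]=\tau(\lambda)$ and $D_{F,j_F}=(D_{E,j_E})^t$. As in \eqref{E:herm} we obtain
$\det(V^{-1}D_{F,j_F}^+)=\det(V^{-1}D_{E,j_E}^-)$. Now multiply the two instances of \eqref{E:def}
and use \eqref{E:prod}.
\end{proof}

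Take $F=E$ and $b$ symmetric. In the notation of \cite{BH07} we have $\theta_b=-2\omega_{E,b}$, and
the coEuler structure dual to $\mathfrak e_X$ is $\mathfrak e_X^*=[g,X^*\Psi(g)]$. The proposition
then reads
\begin{equation}\label{E:BH}
(\rho^\an_{E,X})^2=\tau^\an_{E,\mathfrak e_X^*,[b]}.
\end{equation}
So Theorem~\ref{T:anom} implies the anomaly formula of Burghelea and Haller. It also shows directly
that the right hand side is independent of the homotopy class $[b]$.

\section{A Cheeger--M\"uller type formula with phase and sign}\label{S:CM}

The proof of the following theorem is given in Section~\ref{S:witten}. A field $Y$ as in its
statement always exists, by Lemma~\ref{L:grad}.

\begin{theorem}\label{T:red}
Let $E$ be a flat complex vector bundle over a closed connected manifold. Let $X$ be an admissible
vector field, and let $Y$ be an admissible Morse--Smale gradient homotopic to $X$. Then
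$$
\rho^\an_{\hat E,X}=\rho^\comb_{\hat E,Y}.
$$
\end{theorem}

Suppose now that $X$ has no zeros. Besides an Euler structure, $X$ then determines an orientation
$\mathfrak o_X$ of $\det H(M;\R)$, namely the one on which the real linear form $\rho^\an_{\C,X}$ is
positive. This orientation can be described without zeta functions. The real operator
$d+d^*+T\hat c(X)$ is invertible for large $T$, which orients the determinant line of its even part,
and $\mathfrak o_X$ results by transporting this orientation to $T=0$. The two descriptions agree
because the sign of $\det(V^{-1}(D_T^++K))$, for real smoothing $K$, orients these lines continuously
in $T$, and $\det(A^++T)>0$ for large $T$.

\begin{theorem}\label{T:abs}
In the situation of Theorem~\ref{T:red} assume that $X$ has no zeros. Then, as linear forms on
$\det H(M;E)$,
$$
\rho^\an_{E,X}=\rho^\comb_{E,Y,\mathfrak o_X}.
$$
\end{theorem}

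\begin{proof}
Let $S(E)$ be the quotient of the two sides. It is multiplicative under direct sums. Compute
$\rho^\an_{\hat E,X}$ with $\phi=0$ and with $j$ a direct sum. Then \eqref{E:def} splits into a factor
for $E$ and a factor for the summand $E_0$ in degree one. By \eqref{E:combsplit} the combinatorial
torsion splits in the same way. Theorem~\ref{T:red} thus gives $S(E)\cdot s=1$, where $s$ depends only
on $E_0$. Applying this to $E_0$ in place of $E$ we find $S(E)=S(E_0)=S(\C)^r$. Now $|S(\C)|=1$ by
\eqref{E:mod} and the Cheeger--M\"uller theorem, and $S(\C)>0$ by the choice of $\mathfrak o_X$.
\end{proof}

In view of \eqref{E:BH}, squaring gives a new proof of \cite[Conjecture~5.1]{BH07}. Two other choices
of $\nabla'$ lead to simple statements.

\begin{corollary}
Let $X$ be a unit vector field on $(M,g)$, and let $Y$ be as above.
\begin{enumerate}
\item[(i)] There is a local constant $\mu_0\in\R$, depending only on $g$ and $X$, with the following
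property. Let $E$ be any flat bundle of rank $r$, and take $\nabla'=\nabla$. If $\Delta$ is invertible,
then
$$
\rho^\comb_{E,Y,\mathfrak o_X}=e^{-r\mu_0/2}\cdot
\frac{\prod_q\det(\Delta_q)^{(-1)^q\lfloor q/2\rfloor}}{\det\bigl(\hat c(X)(d+\delta)^+\bigr)}.
$$
\item[(ii)] If $H(M;E)=0$, then for every Hermitian metric on $E$ we have
$$
\arg\rho^\comb_{E,Y,\mathfrak o_X}=-\arg\det\bigl(\hat c(X)(d+d^*)^+\bigr)\mod2\pi.
$$
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) we have $\theta=0$. By locality $\mu=r\mu_0$, where $\mu_0$ is the value for the trivial line
bundle. Part (ii) follows from \eqref{E:phase}.
\end{proof}

\subsection*{The circle}

Let $M=\R/2\pi\Z$ with coordinate $t$, and let $X=\partial_t$. On the trivial line bundle take
$\nabla=d+a\,dt$ and $\nabla'=d+a'dt$, with constants $a,a'\in\C\setminus\ii\Z$. Then
$A^+=\partial_t+a$, and the Hurwitz zeta function gives $\det A^+=1-e^{-2\pi a}$. Moreover $m_0=m_1=0$,
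and $\Psi_V=-\frac12$, so that $\int_M\theta\wedge\Psi_V=\pi(a-a')$. Finally
$$
D_T^-D_T^+=\bigl(T+\tfrac{a-a'}2\bigr)^2-\bigl(\partial_t+\tfrac{a+a'}2\bigr)^2,
$$
whose $\log\det$ is $2\pi T+\pi(a-a')+o(1)$. Hence $\mu=\pi(a-a')$, the two local terms in \eqref{E:def}
cancel, and
$$
\rho^\an_{E,X}=(1-e^{-2\pi a})^{-1}.
$$
On the other side, take a function which increases outside $B$ and has two critical points. With the
$1$-cell oriented by $X$, its Morse differential is multiplication by $1-e^{-2\pi a}$. This is the
orientation selected by $\mathfrak o_X$, because for $a=a'=0$ and $j(1)=dt$ one has
$\det(V^{-1}D_j^+)=2\pi>0$. So the two torsions agree, as Theorem~\ref{T:abs} asserts.

\section{Proof of the anomaly formula}\label{S:anom}

We use the following proposition, which is proved in Section~\ref{S:symb}. Let $W$ be the sum of an odd
section of $\mathcal F_1$ and an odd smoothing operator. Write that section as
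$\sum_i(c^iw_i+\hat c^iw_i')$ modulo $\mathcal F_0$, with $w_i,w_i'\in\End\EE$, and put
$w=\sum_i\str_\EE(w_i)e^i$.

\begin{proposition}\label{P:local}
For every invertible $D\in\mathcal D$ and every such $W$,
$$
\str^{V^{-1}D}(D^{-1}W)=\str^{D^2}(D^{-1}W)+2\int_Mw\wedge\Psi_V.
$$
\end{proposition}

Let $g$, $\nabla'$ and $V$ depend smoothly on a parameter $u$, and let a dot denote the derivative at
$u=0$. Choose $\lambda$ so that no eigenvalue of $\Delta$ has modulus $\lambda$ for $u$ near $0$.

\begin{lemma}\label{L:var}
One can choose $j$ smoothly in $u$, with $[j]$ constant, such that
$$
\partial_u|_0\log\prod_q\det(\Delta_q')^{(-1)^qq}=\str^{D_j^2}(D_j^{-1}\dot D_j).
$$
\end{lemma}

\begin{proof}
Write operators in block form with respect to $C\oplus\Omega'$ at $u=0$. The operator $\dot P$ is
off-diagonal and commutes with $d$. Let $\gamma$ be the $\Omega'$-block of $\partial_u|_0(P'\delta P')$.
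It has degree $-1$, and $[d,\gamma]$ is the only non-zero diagonal block of $\dot\Delta'$. Let $N$ be the
degree operator. Since $[N,d]=d$, Proposition~\ref{P:facts}(i) gives
\begin{equation}\label{E:varprod}
\begin{split}
\partial_u|_0\log\prod_q\det(\Delta_q')^{(-1)^qq}
&=\fp_{s=0}\str_{\Omega'}\bigl(N[d,\gamma]\Delta^{-s-1}\bigr)\\
&=\fp_{s=0}\str_{\Omega'}\bigl(d\gamma\Delta^{-s-1}\bigr).
\end{split}
\end{equation}
For small $u$ the operator $U_u=P_uP_0+P_u'P_0'$ is a chain automorphism. It induces the identity in
cohomology and maps $C_0$ onto $C_u$. Put $j_u=U_uj_0U_u^{-1}$; then $[j_u]$ is constant. Since $\dot U$
is off-diagonal, the diagonal blocks of $\dot D_j$ are $0$ and $\gamma$. Only operators of degree zero
contribute to a supertrace. So by \eqref{E:tri}, $\str^{D_j^2}(D_j^{-1}\dot D_j)$ equals the right hand
side of \eqref{E:varprod}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:anom}]
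The form $\rho=\rho_{g,\nabla',V}$ is non-zero and depends smoothly on $u$. It therefore suffices to show
that $\rho^2$ is constant. Put $A_j=V^{-1}D_j$. From \eqref{E:square}, Lemma~\ref{L:var} and
Proposition~\ref{P:facts}(i) we get
\begin{equation}\label{E:var}
\partial_u|_0\log\rho^2=\bigl(\str^{D_j^2}-\str^{A_j}\bigr)(D_j^{-1}\dot D_j)
+\str^{A_j}(V^{-1}\dot V)+\partial_u|_0\int_M\theta\wedge\Psi_V.
\end{equation}
Note that $\dot D_j-\dot\delta$ is smoothing.

First let only $\nabla'=\nabla+a$ vary. Then $\dot\delta=\frac12\sum_i(c^i-\hat c^i)\dot a(e_i)$, so that
$w=\frac12\dot\theta$ for $W=\dot D_j$. By Proposition~\ref{P:local} the first and the last term in
\eqref{E:var} cancel, and the middle one is zero. Since connections form an affine space, $\rho$ does not
depend on $\nabla'$.

We may now take $\nabla'=\nabla$ and let $g$, $X$ and $\phi$ vary. Then $\theta=0$, and the remaining terms
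in \eqref{E:var} are local by Proposition~\ref{P:facts}(iii) and (iv). Cover $M$ by $B$ and by balls which
miss $\supp\phi$. Over each of these sets there is a parallel isomorphism $E\cong E_0$, over $B$ the given
one, and it intertwines the operators $D$ and $V$ for all small $u$. Hence \eqref{E:var} has the same value
for $E$ as for $E_0$. For $E_0$ choose a basis, the corresponding constant metric, and a real orthogonal $j$.
Then $\sdet(V^{-1}D_j)=1$ by \eqref{E:herm}. By \eqref{E:square}, $\rho^2$ is the complexified Ray--Singer
scalar product of a trivial real bundle, which depends on neither $g$ nor $V$. So \eqref{E:var} vanishes.

Finally, any two choices of $(g,X,\phi)$ with homotopic vector fields are joined by a piecewise smooth path
of such choices.
\end{proof}

\section{Asymptotic expansion of the resolvent}\label{S:symb}

We prove Proposition~\ref{P:local} by counting Clifford variables in symbols. The method is Getzler's
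\cite{G83}, with $c^i$ and $\hat c^i$ given equal weight as in \cite[Section~4]{BZ92}.

\subsection*{Filtered symbols}

Fix $x\in M$. Use normal coordinates centered at $x$, and trivialize $\mathcal E$ by radial parallel
transport. Then the $c^i$ and $\hat c^i$ are constant, and the connection form takes values in
$\mathcal F_2$ and vanishes at $x$.

We say that a classical symbol $\sum_k\sigma_{m-k}$ has \emph{type} $(m,p)$ if $\sigma_{m-k}$ takes values in
$\mathcal F_{2k+p}$ for every $k$. Its \emph{model} is the finite sum over $k$ of the classes of
$\sigma_{m-k}(x,\cdot)$ in $\mathcal F_{2k+p}/\mathcal F_{2k+p-1}$. In the composition formula, derivatives
lower the order and do not raise the filtration degree. Hence types add and models multiply. If an elliptic
symbol of type $(2,0)$ has scalar principal part, the usual recursion shows that its parametrix has type
$(-2,0)$ and the inverse model. All this holds for symbols with a parameter as well. By Cauchy's integral it
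carries over to complex powers.

Let $D\in\mathcal D$ be as in \eqref{E:class}. The Lichnerowicz formula gives, modulo smoothing operators,
\begin{multline*}
D^2=-\tr_g\nabla^2+\tfrac14\mathrm{scal}
+\tfrac18\sum_{i,j,k,l}g\bigl(e_k,R(e_i,e_j)e_l\bigr)c^ic^j\hat c^k\hat c^l\\
+\sum_i[c^i,Z]\nabla_{e_i}+\sum_ic^i(\nabla_{e_i}Z)+Z^2.
\end{multline*}
Here $[c^i,Z]\in\mathcal F_0$, and the last two terms lie in $\mathcal F_2$. Thus $D$ has type $(1,1)$ and
$D^2$ has type $(2,0)$. With $\xi=\sum_i\xi_ie^i$, their models are
\begin{equation}\label{E:model}
\ii\xi\qquad\text{and}\qquad|\xi|^2+\mathcal R.
\end{equation}
If $K=0$, then
$$
D_T^2=D^2+T\sum_ic^i(\nabla_{e_i}V)+T[Z,V]+T^2V^2,
$$
where $[Z,V]\in\mathcal F_1$, and $\nabla_{e_i}V=\hat c(\nabla_{e_i}X)$ modulo $\mathcal F_0$. Regard $T$ as a
parameter of order one. Then $D_T$ and $D_T^2$ again have types $(1,1)$ and $(2,0)$, with models
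\begin{equation}\label{E:modelT}
\ii\xi+T\hat X\qquad\text{and}\qquad|\xi|^2+T^2V^2+T\nabla\hat X+\mathcal R.
\end{equation}

\subsection*{Certain supertraces}

For a pseudodifferential operator $L$ let $\sigma_L(x,\xi)$ be its full symbol at $x$, computed in the
coordinates and the trivialization centered at $x$, after cutting off the kernel near the diagonal. Put
$$
\Str L=(2\pi)^{-n}\int_M\int_{T_x^*M}\tfrac12\str\bigl(\sigma_L(x,\xi)+\sigma_L(x,-\xi)\bigr)\,d\xi\,dx
$$
whenever this converges absolutely. The functional $\Str$ is linear, it is the ordinary supertrace on
operators of order less than $-n$, and it depends only on the kernel near the diagonal.

\begin{lemma}\label{L:Str}
For $D$ and $W$ as in Proposition~\ref{P:local}, $\Str(D^{-1}W)$ exists and equals $\str^{D^2}(D^{-1}W)$.
\end{lemma}

\begin{proof}
By \eqref{E:model} the operator $L_s=D(D^2)^{-1}W(D^2)^{-s}$ has type $(-1-2s,2)$, and its model is odd in
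$\xi$. Its component of order $-1-2s-k$ lies in $\mathcal F_{2k+2}$. The supertrace of this component vanishes
for $k<n-1$. For $k=n-1$ it is determined by the model, so it is odd in $\xi$. The integrand of $\Str L_s$ is
therefore $O(|\xi|^{-n-1-2\Re s})$, locally uniformly in $s$. Thus $\Str L_s$ is holomorphic for
$\Re s>-\frac12$, and for large $\Re s$ it equals $\str L_s$. Now put $s=0$.
\end{proof}

\begin{lemma}\label{L:limit}
If $D\in\mathcal D$ is a differential operator and $W$ is an odd section of $\mathcal F_1$, then
$$
\lim_{T\to\infty}\Str(D_T^{-1}W)=-2\int_Mw\wedge\Psi_V.
$$
\end{lemma}

\begin{proof}
In the calculus with parameter, $D_T^{-1}W$ has type $(-1,2)$. So the supertrace of its symbol is
$\str\sigma_{-n}(x,\xi,T)+O((|\xi|+T)^{-n-1})$, and the remainder contributes $O(T^{-1})$. The first term is
read off from the top degree part of the model
$$
(\ii\xi+T\hat X)\bigl(|\xi|^2+T^2V^2+T\nabla\hat X+\mathcal R\bigr)^{-1}\sum_i(e^iw_i+\hat e^iw_i').
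$$
The summand $\ii\xi$ drops out upon symmetrizing in $\xi$. Each of $\nabla\hat X$ and $\mathcal R$ contains
equally many variables $e^i$ and $\hat e^i$, so the $w_i'$ do not contribute to the top degree of the rest.
What remains is homogeneous of degree $-n$ in $(\xi,T)$ and $O(|\xi|^{-n-1})$ for fixed $T$. Its integral over
$\xi$ does not depend on $T$, and we put $T=1$. Write the inverse as the integral of an exponential, and
integrate over $\xi$. By \eqref{E:ber} the limit is the integral over $M$ of
$$
\int_0^\infty t^{-n/2}\Ber\Bigl(\hat X\exp\bigl(-tV^2-t\nabla\hat X-t\mathcal R\bigr)\,w\Bigr)dt.
$$
The factor $t^{-n/2}$ is absorbed by the substitution $\hat e^i\mapsto t^{-1/2}\hat e^i$. Moving $w$ past
$\hat X$ gives a sign. By \eqref{E:MQ} the result is $-2w\wedge\Psi_V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}]
By \eqref{E:poly}, $p(T)=(\str^{A+T}-\str^{D_T^2})(D_T^{-1}W)$ is a polynomial, and we have to find $p(0)$. To
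compute $p$ we may discard the smoothing parts of $D$ and $W$ and take $T$ large. We have
$D_T^{-1}W=(A+T)^{-1}V^{-1}W$. Lemmas~\ref{L:LIM}, \ref{L:Str} and \ref{L:limit} therefore give
$p(0)=\LIM_{T\to\infty}p(T)=2\int_Mw\wedge\Psi_V$.
\end{proof}

The same count gives the familiar local Gauss--Bonnet formula, which is needed in Section~\ref{S:gen}. It
involves no mass term.

\begin{lemma}\label{L:GB}
Let $\EE=E$, let $D\in\mathcal D$, and let $Q$ be an even weight with $Q-D^2$ smoothing. Then
$\str^Q(\alpha)=\int_M\tr(\alpha)\,\mathrm e(g)$ for all $\alpha\in\Gamma(\End E)$.
\end{lemma}

\begin{proof}
The operator $\alpha Q^{-s}$ has type $(-2s,0)$ and model $\alpha(|\xi|^2+\mathcal R)^{-s}$. If $n=2m$, the
supertrace of its symbol is that of $\binom{-s}m|\xi|^{-n-2s}\alpha\mathcal R^m$, restricted to $|\xi|\geq1$,
plus a remainder. The remainder is integrable for $s$ near $0$ and vanishes at $s=0$. For odd $n$ there is only
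the remainder. As $s\to0$,
$$
(2\pi)^{-n}\binom{-s}m\int_{|\xi|\geq1}|\xi|^{-n-2s}d\xi\longrightarrow\frac{(-1)^m}{(4\pi)^mm!}.
$$
Now apply \eqref{E:ber}.
\end{proof}

\section{Application to the Witten deformation}\label{S:witten}

In this section we prove Theorem~\ref{T:red}. By Theorem~\ref{T:anom} we may assume that $X=Y=\grad_gf$, and
that $\phi=1$ on a neighborhood $U$ of the zeros of $Y$. Choose a Hermitian metric on $E$ which is parallel over
$B$, and give $E_0$ the constant metric which agrees with it there. Call the resulting metric on $\hat E$ $h$.
Then $V$ is selfadjoint. Put $D=d+d^*$ and $S=\rho^\an_{\hat E,Y}/\rho^\comb_{\hat E,Y}$.

\subsection*{The absolute value}

Let $\|\cdot\|_\Mil$ be the Milnor metric, which $h$ induces on $\det C(Y;\hat E)$. The theorem of Bismut and
Zhang \cite[Theorem~0.2]{BZ92}, applied to $E$ and to $E_0$, states that
$$
\|\cdot\|_\RS^2\cdot\exp\int_M\theta\wedge Y^*\Psi(g)=\|\cdot\|_\Mil^2.
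$$
Here $\theta$ vanishes on $B$, and $\Psi_V=Y^*\Psi(g)$ outside $B$. Since $v$ is unitary, we have
$|[v^+](\cdot)|=\|\cdot\|_\Mil$. So \eqref{E:mod} gives $|S|=1$. It remains to prove $S>0$.

\subsection*{Small eigenvalues}

Put $\tilde D=D+T\hat c(Y)$. All limits below are for $T\to\infty$. Let $J:C(Y;\hat E)\to\Omega$ be the isometry
which sends a vector $e$ at the zero $x$ to a positive multiple of
$$
\eta_0(|y|)\,e^{-T|y|^2/2}\,dy_1\wedge\cdots\wedge dy_{\ind x}\otimes e.
$$
Here $\eta_0$ is a fixed cutoff function with small support, so that these forms are supported in $U$, and the
coordinates are compatible with the orientation of the unstable cell. Note that $vJ=Jv$. Put $\Pi=JJ^*$, and let
$P_T$ be the spectral projection of $\tilde D^2$ for $[0,1]$. We use three facts from the theory of Helffer and
Sj\"ostrand \cite{HS85}, in the form proved in \cite[Section~6]{BZ94}.
\begin{enumerate}
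\item[(a)] $\|\tilde DJ\|\to0$.
\item[(b)] For large $T$ the rank of $P_T$ is $\dim C(Y;\hat E)$.
\item[(c)] $\Int\circ\,e^{Tf}P_TJ=p_T(1+o(1))$, where $p_T$ multiplies the summand at each zero by a positive number.
\end{enumerate}
It follows from (a) and (b) that $P_TJ-J$, $P_T-\Pi$, $\tilde DP_T$ and $[\tilde D,\Pi]$ tend to zero in norm.

Away from the zeros of $Y$ the operator $\tilde D$ is elliptic with parameter $T$. Put
$\|\omega\|_{k,T}=\sum_{l\leq k}T^{k-l}\|\omega\|_{H^l}$. If the function $\eta$ vanishes near these zeros, then for
large $T$
\begin{equation}\label{E:ell}
\|\eta\omega\|_{k+1,T}\leq C_{k,\eta}\|\tilde D(\eta\omega)\|_{k,T}.
\end{equation}

For $t\in[0,1]$ consider the selfadjoint operators
$$
G_t=\tilde D+L_tv\in\mathcal D,\qquad L_t=(1-t)\Pi+tT\phi.
$$
They connect $G_0=\tilde D+JvJ^*$ with $G_1=D+TV$.

\begin{lemma}\label{L:gap}
For large $T$ every $G_t$ is invertible, and $\|G_t^{-1}\|\leq2$.
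\end{lemma}

\begin{proof}
Over $B$ the involution $v$ anticommutes with $\tilde D$ and commutes with $L_t$. Hence
$$
G_t^2=\tilde D^2+L_t^2+(1-t)[\tilde D,\Pi]v+tTc(d\phi)v.
$$
Since $\phi\Pi=\Pi\phi=\Pi$, we have $L_t^2\geq\Pi$ for $T\geq1$. Take $\eta$ as in \eqref{E:ell} and equal to one on
$\supp d\phi$. Then $T\|\eta\omega\|\leq C(\|\tilde D\omega\|+\|\omega\|)$. So the quadratic form of the last term is
$O(T^{-1})(\|\tilde D\omega\|^2+\|\omega\|^2)$. As $\tilde D^2\geq1-P_T$, we conclude, uniformly in $t$, that
$$
G_t^2\geq(1-o(1))(1-P_T)+\Pi-o(1)\geq1-o(1).\qedhere
$$
\end{proof}

For non-zero elements $a,a'$ of a complex line which depend on $T$, write $a\sim a'$ if the phase of $a/a'$ tends to
one. We claim that
\begin{equation}\label{E:step}
S\sim\det(V^{-1}G_0^+)^{-1}.
\end{equation}
By Theorem~\ref{T:anom} we may compute $\rho^\an_{\hat E,Y}$ with $\lambda=1$ and with the connection adjoint to
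$\nabla$ for the metric $e^{-2Tf}h$. The operator $V$ is selfadjoint for this metric too, so \eqref{E:phase} applies.
Conjugation by $e^{-Tf}$ fixes $V$ and turns the corresponding operator $d+\delta$ into $\tilde D$. Put $I=P_TJ$, an
isomorphism onto the image of $P_T$, and choose $j=Iv^+I^{-1}$ in the conjugated picture. The chain isomorphism
$\Int\circ\,e^{Tf}$ carries $j$ to the conjugate of $v^+$ by $p_T(1+o(1))$. Thus $[j]\sim\rho^\comb_{\hat E,Y}$. Moreover
$$
\tilde D_j-G_0=IvI^{-1}P_T-JvJ^*-\tilde DP_T
$$
has bounded rank and tends to zero in norm. By Lemma~\ref{L:gap} and Proposition~\ref{P:facts}(ii), the quotient
$\det(V^{-1}\tilde D_j^+)/\det(V^{-1}G_0^+)$ tends to one. This proves \eqref{E:step}.

\subsection*{The phase along the path}

The deformation $G_t$ takes place in $B$, where $E$ cannot be distinguished from the trivial bundle. This is why it does
not move the phase.

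\begin{lemma}\label{L:path}
We have $\det(V^{-1}G_0^+)\sim\det(V^{-1}G_1^+)$.
\end{lemma}

\begin{proof}
Put $W=\partial_tG_t=(T\phi-\Pi)v$. This is a section of $\mathcal F_0$ plus a smoothing operator, so $w=0$. By
\eqref{E:herm}, Propositions~\ref{P:facts}(i) and \ref{P:local}, and Lemma~\ref{L:Str},
\begin{equation}\label{E:arg}
2\ii\,\partial_t\arg\det(V^{-1}G_t^+)=\partial_t\log\sdet(V^{-1}G_t)=\Str(G_t^{-1}W).
\end{equation}
Let $H_t$ be the operator constructed like $G_t$, with $E_0$ in place of $E$. It agrees with $G_t$ over $B$ and
satisfies Lemma~\ref{L:gap}. It is real in an orthonormal basis of $E_{x_0}$, so that $\sdet(V^{-1}H_t)=1$. Therefore
\eqref{E:arg} for $H_t$ gives $\Str(H_t^{-1}W)=0$.

Choose $\psi\in C_c^\infty(B)$ equal to one near $\supp\phi$. Then $\psi W=W$ and $G_t\psi=\psi H_t+c(d\psi)$, whence
$$
G_t^{-1}W=\psi H_t^{-1}W-G_t^{-1}c(d\psi)H_t^{-1}W.
$$
The kernel of the first term is compactly supported in $B\times B$, and near the diagonal it equals that of $H_t^{-1}W$.
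So $\Str$ vanishes on this term. The second term is smoothing, and we estimate its trace norm.

Let $\omega=H_t^{-1}W\omega_0$, so that $\|\omega\|\leq CT\|\omega_0\|$. If $\eta$ vanishes near $\supp\phi$, then
$\eta L_t=\eta W=0$, and hence $\tilde D(\eta\omega)=c(d\eta)\omega$. Apply \eqref{E:ell} for $E_0$ to $k$ such
functions, each equal to one on the support of the preceding one. This gives
$\|c(d\psi)\omega\|_{k,T}\leq C_kT\|\omega_0\|$ for every $k$. Thus $c(d\psi)H_t^{-1}W$ has norm $O(T^{n+2-k})$ as an
operator from $L^2$ to $H^{n+1}$, for every $k>n$. Its trace norm therefore tends to zero, uniformly in $t$. By
Lemma~\ref{L:gap} the right hand side of \eqref{E:arg} tends to zero uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:red}]
We have $V^{-1}G_1^+=A^++T$, where $A=V^{-1}D$ does not depend on $T$. For large $T$ the function
$\vartheta(T)=\Im\log\det(A^++T)$ is continuous. By \eqref{E:step}, Lemma~\ref{L:path} and $|S|=1$, we have
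$e^{-\ii\vartheta(T)}\to S$. Being continuous, $\vartheta(T)$ itself converges. Its limit must be the constant term of its
asymptotic expansion, which is zero by Lemma~\ref{L:LIM}. Hence $S=1$.
\end{proof}

\section{Arbitrary Euler characteristic}\label{S:gen}

Theorem~\ref{T:red} places no condition on $\chi(M)$. To remove the trivial summand from its statement, use the
identification
$$
\det H(M;\hat E)\cong\det H(M;E)\otimes(\det E_{x_0})^{-\chi(M)}\otimes\det H(M;\C)^{-r},
$$
with any fixed sign convention. An orientation of $\det H(M;\R)$ singles out a unit vector for the Ray--Singer metric and
one for the Milnor metric. They coincide by the Cheeger--M\"uller theorem. Inserting the first into $\rho^\an_{\hat E,X}$ and
the second into $\rho^\comb_{\hat E,Y}$, we obtain an analytic and a combinatorial linear form on
$\det H(M;E)\otimes(\det E_{x_0})^{-\chi(M)}$. This is the line used in \cite[Section~9]{BH07}, and Theorem~\ref{T:red} says
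that the two forms are equal.

We close with a consequence which involves Laplacians only. Let $b$ be a pairing of $E$ and $F$ as in Section~\ref{S:an}, and
let $Y$ be a Morse--Smale gradient. The values of $b$ at the zeros pair $C(Y;E)$ with $C(Y;F)$. Denote the induced pairing of
$\det H(M;E)$ with $\det H(M;F)$ by $\tau^\Mil_{E,F,Y,b}$.

\begin{theorem}\label{T:pair}
Let $E$ and $F$ be flat complex vector bundles over a closed connected Riemannian manifold $(M,g)$. For every non-degenerate
pairing $b:E\otimes F\to\C$ and every Morse--Smale gradient $Y$,
$$
\tau^\RS_{E,F,g,b}\cdot\exp\int_M\theta_b\wedge Y^*\Psi(g)=\tau^\Mil_{E,F,Y,b}.
$$
\end{theorem}

\begin{proof}
Let $\mathcal S(E,F,b)$ be the quotient of the two sides. We first show that it is invariant under deformations of $b$,
following \cite[Section~6]{BH07}. Write $\dot b=b(\alpha\cdot,\cdot)$. Then $\dot\delta=[\delta,\alpha]$ on $\Omega(M;E)$. Since
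$\delta^2=0$, the operator $\delta$ commutes with $P$, and \eqref{E:varprod} becomes $\fp_{s=0}\str(\alpha P'\Delta'^{-s})$.
Identify the complexes $C_E$, and likewise $C_F$, for nearby parameters by the maps $U_u$ of Lemma~\ref{L:var}. As $\dot U$ is
off-diagonal, the logarithmic derivative of $\tau(\lambda)$ is $\str(\alpha P)$. By Lemma~\ref{L:GB} that of $\tau^\RS$ is
therefore $\str^{\Delta'}(\alpha)=\int_M\tr(\alpha)\,\mathrm e(g)$. The logarithmic derivative of $\tau^\Mil$ is
$\sum_x(-1)^{\ind x}\tr\alpha(x)$, and $\dot\theta_b=d\tr\alpha$. By \eqref{E:dMQ}, $\mathcal S$ is constant.

Choose $B$ so that it contains the zeros of $Y$. After a deformation we may assume that $b$ is parallel over $B$. Put
$\hat b=b\oplus b_{x_0}$. The involutions $v$ on $C(Y;\hat E)$ and $C(Y;\hat F)$ are transposes of each other, so
$\rho^\comb_{\hat E,Y}\otimes\rho^\comb_{\hat F,Y}=\tau^\Mil_{\hat E,\hat F,Y,\hat b}$. Since $\theta_b$ vanishes on $B$,
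Proposition~\ref{P:pair} and Theorem~\ref{T:red} give $\mathcal S(\hat E,\hat F,\hat b)=1$.

Finally, $\mathcal S$ is multiplicative under direct sums. Indeed, for a sum $C_1\oplus C_2$ the isomorphism \eqref{E:KM} is
multiplicative up to the sign with exponent $\chi(C_2)(\dim C_1^+-\dim H^+(C_1))$. Paired complexes have equal dimensions, so the
product of their two signs depends on the cohomology alone. It is thus the same on the analytic and on the combinatorial side. The
trivial summands of $\hat E$ and $\hat F$ contribute the factor one, by the Cheeger--M\"uller theorem. Hence $\mathcal S(E,F,b)=1$.
\end{proof}

For $F=\bar E$ and a Hermitian metric $b$, Theorem~\ref{T:pair} is the theorem of Bismut and Zhang which we used. For $F=E$ and
symmetric $b$ it is the theorem of Su and Zhang \cite[Theorem~3.1]{SZ08}. For $F=E^*$ and the canonical pairing it is the theorem
of Cappell and Miller \cite{CM10}, in the sign convention \eqref{E:KM}. For general $b$, applying \cite{SZ08} to the hyperbolic
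form on $E\oplus F$ gives only the square of the formula.

\end{document}
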